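\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Prescribing curvature without positive Ricci]{Prescribing symmetric functions of the Schouten tensor without positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove existence and compactness of conformal metrics with prescribed $\sigma_k$-curvature on closed $k$-admissible manifolds not conformal to the sphere. Any positive function can be prescribed if $k>n/2-1$. A constant can be prescribed if $k>n/2-4$, and for every $k$ if the Weyl tensor and its gradient have no common zero. The results extend to general concave symmetric functions.
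\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(M^n,g)$ is a compact connected Riemannian manifold without boundary, and $n\ge3$. Its Weyl, Ricci and scalar curvatures are written $W$, $Ric$ and $R$, and its \emph{Schouten tensor} is
\[
A=\frac1{n-2}\Big(Ric-\frac{R}{2(n-1)}\,g\Big).
\]
The Schouten tensor of $g_u=e^{-2u}g$ is
\begin{equation}\label{Achange}
A_u=A+\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g.
\end{equation}
Prescribing the $k$-th elementary symmetric function of its eigenvalues, a problem introduced by Viaclovsky \cite{V}, amounts to solving
\begin{equation}\label{hessk}
\sigma_k^{1/k}(A_u)=f(x)e^{-2u},
\end{equation}
where eigenvalues are taken with respect to $g$. Let $\Gamma_k^+=\{\sigma_1>0,\dots,\sigma_k>0\}\subset\R^n$. We call $u$, or $g_u$, \emph{$k$-admissible} if the eigenvalues of $A_u$ lie in $\Gamma_k^+$ everywhere. The equation is elliptic at such functions.

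Gursky and Viaclovsky \cite{GV07} proved existence and compactness for \eqref{hessk} when $k>n/2$. Their proof rests on the fact that admissible metrics then have positive Ricci curvature. This fails for $k<n/2$, which is the range that concerns us.

\begin{theorem}\label{Main}
Let $2\le k\le n$. Suppose $g$ is $k$-admissible and $(M^n,g)$ is not conformal to the round sphere. Let $f\in C^\infty(M)$ be positive, and assume one of the following:
\begin{itemize}
\item[(a)] $k>n/2-1$;
\item[(b)] $k>n/2-4$, and $f$ is constant;
\item[(c)] $|W|+|\nabla W|>0$ on $M$, and $f$ is constant.
\end{itemize}
Then \eqref{hessk} has a smooth $k$-admissible solution, and these solutions form a compact subset of $C^m(M)$ for every $m$.
\end{theorem}

Existence for constant $f$ is known when $k\le2$, and every $k\ge3$ satisfies (b) when $n\le13$. For $n\ge4$ the bundle of algebraic Weyl tensors has rank greater than $n$, so by jet transversality a generic metric has nowhere vanishing Weyl tensor. Hence:

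\begin{corollary}
If $n\le13$, then for every $k$, each $k$-admissible metric is conformal to a $k$-admissible metric of constant $\sigma_k$-curvature. In any dimension this holds for a $C^\infty$-open and dense set of $k$-admissible metrics.
\end{corollary}

The range in (a) is optimal for the underlying estimate.

\begin{theorem}\label{Sharp}
In case (a), $\|u\|_{C^2}$ is bounded in terms of $(M,g)$ and an upper bound for $\|\log f\|_{C^2}$. Whenever $2\le k\le n/2-1$, there is no such bound on the standard $\mathbf{RP}^n$.
\end{theorem}

\begin{remark}
We do not claim that the range in (b) is optimal. When $3\le k\le n/2-4$ and $W$, $\nabla W$ have a common zero, our results do not decide existence. The proof uses the positive mass theorem in dimension $n$ (Theorem \ref{PMT}), except in case (c) with $n\ge11$.
\end{remark}

\subsection{Prior results}

The closest earlier theorem is that of Li and Nguyen \cite{LN14}, who extended \cite{GV07} to $k\ge n/2$; see also Trudinger and Wang \cite{TW09,TW10}, and Chang, Gursky and Yang \cite{CGY} for $(n,k)=(4,2)$. For $k<n/2$, Li and Nguyen obtained compactness only among solutions obeying a fixed lower Ricci bound.

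For $2\le k<n/2$ and constant $f$, existence was known in two situations. Locally conformally flat manifolds were treated by Guan and Wang \cite{GWflow} and by Li and Li \cite{LL03,LL05}, the latter also proving compactness. The case $k=2$ is due to Ge and Wang \cite{GeW} and to Sheng, Trudinger and Wang \cite{STW}. By Branson and Gover \cite{BG}, these are precisely the situations in which the equation is variational. Theorem \ref{Main} requires no variational structure.

Compactness on general manifolds has remained open even for $k=2$, $n\ge5$; see the discussion by Deng and Lu \cite{DL}, who expand the nonlinear Green's functions of \cite{LN23} with this question in view. Case (b) settles it for $n\le11$. Some restriction is needed, because Deng, Lu and Wei \cite{DLW} have found non-compact families for $k=2$, $n\ge27$. For axisymmetric solutions on the sphere, Li, Nguyen and Wang \cite{LNW} showed that compactness is governed by comparing $n-2k$ with the order of flatness of $f$. The same number appears here.

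When $k=1$, compactness holds for $n\le24$ \cite{LZ,Mar,KMS} and can fail for $n\ge25$ \cite{Br,BM}. Condition (c) is the one used for $k=1$ by Li and Zhang \cite{LZ}.

\subsection{Outline of proof}

A variant of the deformation in \cite{GV04,GV07} reduces the problem to a lower bound for $u$. To prove this bound we follow the general plan of Schoen \cite{Sch}, as developed in \cite{LZ,Mar,KMS}: a Pohozaev-type identity forces the Weyl tensor to be small at a blow-up point, and the positive mass theorem gives a contradiction.

The obstacle is that \eqref{hessk} degenerates away from the core of a bubble, where the usual pointwise upper bounds are unavailable. We therefore use the equation only in the core of the highest bubble. Elsewhere we use two linear inequalities, and we never need to locate other bubbles.

The first inequality is the lower bound for the scalar curvature given by concavity. In Section \ref{blowup} it yields a pointwise \emph{lower} bound for the conformal factor, and an \emph{upper} bound for its spherical means. In Section \ref{rescaled} these combine to show that, on a suitable small annulus, the conformal factor is very close in $L^1$ to a multiple of the Green's function of the conformal Laplacian.

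The second inequality is a supporting half-space of the cone. In Section \ref{singular} it carries the $L^1$ estimate from the small annulus out to unit scale. In Section \ref{final} we show that the resulting decay is possible only on the sphere.

\subsection{Other symmetric functions}

Let $\Gamma\subset\R^n$ be an open convex symmetric cone, and let $F\in C^\infty(\Gamma)\cap C^0(\ol\Gamma)$. Assume:
\begin{itemize}
\item[(i)] $F$ is concave, symmetric and $1$-homogeneous;
\item[(ii)] $F$ is positive in $\Gamma$ and vanishes on $\partial\Gamma$;
\item[(iii)] $\partial F/\partial\lambda_j>0$ in $\Gamma$ for all $j$;
\item[(iv)] $\Gamma_n^+\subset\Gamma\subsetneq\Gamma_1^+$.
\end{itemize}
The excluded cone $\Gamma_1^+$ corresponds to scalar curvature. As in \cite{LN14}, let $\mu$ be the largest number with $(-\mu,1,\dots,1)\in\ol\Gamma$. The permutations of $(1-n,1,\dots,1)$ generate $\{\sigma_1=0\}$ as a convex cone, so (iv) gives $0\le\mu<n-1$. Put
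\begin{equation}\label{kappa}
\kappa=n\,\frac{\mu-1}{\mu+1}<n-2 .
\end{equation}
The cones treated in \cite{GV07} are those with $\kappa<0$. The existence theorem of \cite{LN14} covers $\kappa\le0$.

\medskip\noindent{\bf Example 1.} For $F=(\sigma_k/\sigma_l)^{1/(k-l)}$ on $\Gamma_k^+$, with $0\le l<k$ and $k\ge2$, one has $\mu=(n-k)/k$ and $\kappa=n-2k$.

\medskip\noindent{\bf Example 2.} For $F(A)=\sigma_k^{1/k}(Ric)$ with $Ric\in\Gamma_k^+$ and $k\ge2$, one has $\kappa=(n-k)(n-2)/(n-1)$.
\medskip

We now call $u$ \emph{admissible} if the eigenvalues of $A_u$ lie in $\Gamma$.

\begin{theorem}\label{Main2}
Let $(F,\Gamma)$ satisfy (i)--(iv). Suppose $g$ is admissible and $(M^n,g)$ is not conformal to the round sphere. Let $f\in C^\infty(M)$ be positive, and assume one of the following:
\begin{itemize}
\item[(a)] $\kappa<2$;
\item[(b)] $\kappa<8$, and $f$ is constant;
\item[(c)] $|W|+|\nabla W|>0$ on $M$, and $f$ is constant.
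\end{itemize}
Then the smooth admissible solutions of $F(A_u)=fe^{-2u}$ form a non-empty compact subset of $C^m(M)$ for every $m$. In case (a), the bound for $\|u\|_{C^2}$ depends on $f$ only through an upper bound for $\|\log f\|_{C^2}$.
\end{theorem}

By \eqref{kappa}, every pair $(F,\Gamma)$ is covered for all $f$ when $n\le4$, and for constant $f$ when $n\le10$. By Example 1, Theorem \ref{Main2} contains Theorem \ref{Main} and the first half of Theorem \ref{Sharp}. The second half is proved in the Appendix. From now on we normalize $F(2,\dots,2)=1$ and write $p=\frac{n+2}{n-2}$.

\section{The deformation}

Let $f_0=F(A_g)>0$. The estimate to be proved is the following.

\begin{theorem}\label{apriori}
Under the hypotheses of Theorem \ref{Main2}, there is a constant $C$ such that $u\ge-C$ for every constant $c\in[0,1]$ and every admissible solution of
\begin{equation}\label{ceq}
F(A_u)=cf_0+fe^{-2u}.
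\end{equation}
In case (a), $C$ depends on $f$ only through an upper bound for $\|\log f\|_{C^2}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Main2}, assuming Theorem \ref{apriori}]
Scale $g$ to have unit volume. Adapting \cite{GV04,GV07}, consider for $t\in[0,1]$
\begin{equation}\label{path}
F(A_u)=(1-t)I(u)f_0+tfe^{-2u},\qquad I(u)=\Big(\int_Me^{-(n+1)u}\Big)^{\frac2{n+1}}.
\end{equation}
At a maximum of $u$ we have $F(A_u)\le f_0$, so $(1-t)I(u)\le1$. At a minimum $F(A_u)\ge f_0$. Since $I(u)\le e^{-2\min u}$, this gives $\min u\le C$.

If $t\ge1/2$, Theorem \ref{apriori} applied to $u-\frac12\log t$ gives $\min u\ge-C$. Suppose $t\le1/2$ and $\min u\le0$. By Lemma \ref{chen} below, $u\le\min u+1$ on a ball of radius $e^{\min u}/C$. Hence $e^{-\min u}\le CI(u)^{(n+1)/2}\le C$.

So $|\min u|\le C$ for all $t$, and Lemma \ref{chen} bounds $\|u\|_{C^2}$. The right side of \eqref{path} is then bounded away from zero, and the eigenvalues of $A_u$ stay in a compact subset of $\Gamma$. The Evans--Krylov and Schauder estimates give bounds of all orders, uniformly in $t$.

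At $t=0$ the two inequalities at the extrema give $I(u)=1$. Then $F(A_u)=F(A_g)$, so $u$ is constant by the strong maximum principle, and $u=0$. The linearization at this solution is $\phi\mapsto F^{jl}\nabla_j\nabla_l\phi+2f_0\int_M\phi$. It has index zero, and it is injective by the same argument. Thus the degree of \cite{Li89}, applied as in \cite[Section 4]{GV04}, is $\pm1$ at $t=0$. By homotopy invariance there is a solution at $t=1$.
\end{proof}

\section{Local estimates}

\subsection{Pointwise estimates}

We quote two results. The first goes back to Guan and Wang \cite{GWloc} for $\sigma_k$. It is \cite[Theorem 1(a)]{Chen}, applied on balls of radius comparable to $\min\{1,e^{\min u}\}$ after dilating them to unit size.

\begin{lemma}\label{chen}
Let $u$ be an admissible solution of $F(A_u)=f_1+f_2e^{-2u}$ on $M$, with $f_1,f_2\ge0$. Then
\[
|\nabla^2u|+|\nabla u|^2\le C(1+e^{-2\min u}),
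\]
where $C$ depends only on $g$, $F$ and bounds for $\|f_1\|_{C^2}$, $\|f_2\|_{C^2}$.
\end{lemma}

\begin{theorem}[{\cite[Theorem 1.3]{LL05}}]\label{liouville}
Let $0<V\in C^2(\R^n)$. If the Schouten endomorphism of $V^{4/(n-2)}|dy|^2$ has eigenvalues $\lambda\in\Gamma$ with $F(\lambda)=1$ everywhere, then up to translation and dilation $V$ equals
\[
U(y)=(1+|y|^2)^{-\frac{n-2}2}.
\]
\end{theorem}

The next lemma contains the two linear inequalities. Part (ii) is a form of the Ricci estimate of \cite{GVW} that is valid for any cone. Set
\[
\nu=1-\frac{\mu}{n-1}\in(0,1],\qquad D(\lambda)=\frac{\sigma_1(\lambda)}{2n}-F(\lambda).
\]

\begin{lemma}\label{algebra}
(i) $D\ge0$ on $\Gamma$. There is $c_F\ge0$ such that $D(\lambda)=(c_F+o(1))|\mathring\lambda|^2$ as $\lambda\to(2,\dots,2)$, where $\mathring\lambda$ is the trace-free part of $\lambda$.

(ii) If $\lambda\in\Gamma$, then $\nu\lambda_j+(1-\nu)\sigma_1(\lambda)\ge0$ for every $j$.
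\end{lemma}

\begin{proof}
By symmetry and homogeneity, the convex function $D$ and its gradient vanish along the diagonal ray. Its Hessian there is invariant under permutations and annihilates $(1,\dots,1)$, so it is a multiple of $|\mathring\lambda|^2$. This gives (i).

For (ii), let $\ell$ be the mean of the entries other than $\lambda_j$. Then $(\lambda_j,\ell,\dots,\ell)\in\Gamma$ by convexity. If $\ell>0$, the definition of $\mu$ gives $\lambda_j+\mu\ell\ge0$. If $\ell\le0$, then $\lambda_j+\mu\ell\ge\sigma_1(\lambda)>0$. Finally, $\lambda_j+\mu\ell=\nu\lambda_j+(1-\nu)\sigma_1(\lambda)$.
\end{proof}

\subsection{Integral estimates}

Fix $N=2n+10$. By \cite[Section 5]{LP}, for each $P\in M$ there is a metric $g_P=\Lambda^{4/(n-2)}g$, with $\Lambda(P)=1$ and $d\Lambda(P)=0$, whose normal coordinates $x$ at $P$ satisfy
\[
\det(g_{jl})=1+O(r^N),\qquad Ric(P)=0,\qquad R=O(r^2),\qquad r=|x|\le r_0.
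\]
Here and in the rest of this section, $g_{jl}$ and all curvatures refer to $g_P$, and $r_0<1/2$. The construction depends smoothly on $P$, locally, so constants can be taken independent of $P$.

A bar denotes the Euclidean mean over the sphere of radius $r$, and $\|\cdot\|^2$ is the mean square over the unit sphere. We write $T=O_*(r^d)$ if $|\partial^jT|\le C_jr^{d-j}$ for all $j$.

Write $(g_{jl})=\exp h$. Then $h(x)x=0$ and $\tr h=O(r^N)$. Let $H_m$ be the term of degree $m$ in the Taylor series of $h$, so that $h=H_2+H_3+O_*(r^4)$. Put
\[
J=(\det g_{jl})^{1/4},\qquad \Delta_h=\partial_j(g^{jl}\partial_l\,\cdot\,),\qquad b=\frac{n-2}{4(n-1)}R+\frac{\Delta_hJ}{J}=O_*(r^2).
\]
The conformal Laplacian $L=\Delta_{g_P}-\frac{n-2}{4(n-1)}R$ satisfies
\[
J\,Lv=(\Delta_h-b)(Jv).
\]
Since $g^{jl}x_l=x_j$, the operator $\Delta_h$ agrees with the Euclidean Laplacian $\Delta$ on radial functions. It is symmetric, so also $\ol{\Delta_h\psi}=\Delta\bar\psi$ for every $\psi$.

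Let $A'$ be the linearization of the Schouten tensor at the Euclidean metric, and define
\[
E_m=A'(H_m)+\frac{m}{1+r^2}H_m,\qquad m=2,3.
\]
These tensors are trace-free because $R=O(r^2)$. Call a continuous function $\Phi\ge0$ on $[0,\infty)$ \emph{outward} if $\Phi(r)>\Phi(1/r)$ for all $r>1$. The following is proved in the Appendix.

\begin{lemma}\label{cubic}
For $m=2,3$:

(i) $\frac14\|\partial H_m\|^2-\frac12\|\dv H_m\|^2\ge\|H_m\|^2$.

(ii) $(1+r^2)^4\ol{|E_m|^2}$ is a combination, with coefficients in $[0,C\|H_m\|^2]$, of at most two outward functions depending only on $n$ and $m$.
\end{lemma}

\begin{lemma}\label{means}
(i) Let $0<d\le N/2$. On any range of radii where $h=O_*(r^d)$, the quantities $\bar R$, $\bar b$ and $Ric(\partial_r,\partial_r)$ are $O(r^{2d-2})$.

(ii) There are numbers $b_m$, with $C^{-1}\|H_m\|^2\le b_m\le C\|H_m\|^2$, such that
\[
\bar b=-b_2r^2-b_3r^4+O(\|H_2\|r^4+r^6).
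\]
\end{lemma}

\begin{proof}
We use the standard expansion (see \cite{Br})
\begin{align*}
R={}&\dv(\dv h-h\dv h)+\tfrac12|\dv h|^2-\tfrac14|\partial h|^2\\
&+O(|h|^2|\partial^2h|+|h||\partial h|^2+r^{N-2}).
\end{align*}
The divergence of a vector field tangent to the spheres has mean zero. The field $h\dv h$ is tangent, and $x\cdot\dv h=-\tr h$. So the first term has mean $O(r^{N-2})$. The Riccati equation gives $Ric(\partial_r,\partial_r)=-\frac14|\partial_rg_{jl}|^2+O(r^{N-2})$. This proves (i).

For (ii), insert the Taylor series of $h$. The quadratic terms pairing $H_3$ with $H_2$ or $H_4$ are odd and have mean zero. The terms pairing $H_2$ or $H_3$ with itself are given by Lemma \ref{cubic}(i). All others are $O(\|H_2\|r^4+r^6)$.
\end{proof}

\subsection{The Green's function}

Since $g$ has positive scalar curvature, $L$ has a positive Green's function $G$ with pole $P$. Normalize it by $r^{n-2}G\to1$. The metric $\hat g=G^{4/(n-2)}g_P$ is scalar-flat, so its Schouten tensor $\hat A$ is trace-free. Define $\xi$ and $\fm$ by
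\[
JG=r^{2-n}(1+\xi),\qquad \fm(r)=r^2\,\ol{\hat A(\partial_r,\partial_r)}.
\]

\begin{lemma}\label{green}
Let $0<d<n-2$. If $b=O_*(r^{d-2})$, then $\xi=O_*(r^d)$; for $d\le4$ this holds uniformly in $P$. We always have
\begin{equation}\label{xiode}
r^{n-1}(r^{2-n}\bar\xi)'=\int_0^r\big(\bar b+\ol{b\xi}\big)(t)\,t\,dt .
\end{equation}
On any range of radii where both $h$ and $\xi$ are $O_*(r^d)$,
\begin{equation}\label{mformula}
\fm=-\frac2{n-2}\big(r^2\bar\xi''+2r\bar\xi'\big)+O(r^{2d}).
\end{equation}
\end{lemma}

\begin{proof}
We have $(-\Delta_h+b)(r^{2-n}\xi)=-br^{2-n}$, while $(-\Delta_h+b)r^{d+2-n}\ge C^{-1}r^{d-n}$ for small $r$. As $\xi\to0$ at $P$, the maximum principle gives $r^{2-n}|\xi|\le Cr^{d+2-n}+\eta JG$ for every $\eta>0$. Let $\eta\to0$, and use Schauder estimates on annuli for the derivatives. Averaging the same equation and integrating gives \eqref{xiode}.

Write $\hat g=r^{-4}e^{-2\chi}g_P$, where $\chi=-\frac2{n-2}\log\frac{1+\xi}{J}$. By \eqref{Achange},
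\[
\hat A(\partial_r,\partial_r)=A(\partial_r,\partial_r)+\chi_{rr}+\frac2r\chi_r+O(|\nabla\chi|^2).
\]
Now \eqref{mformula} follows from Lemma \ref{means}(i).
\end{proof}

\section{The blow-up}\label{blowup}

Suppose Theorem \ref{apriori} fails. Then there are solutions $u_i$ of \eqref{ceq}, with constants $c_i$, such that $u_i(x_i)=\min u_i\to-\infty$ and $x_i\to x_0$. In case (a) we allow $f$ to depend on $i$, with $\|\log f\|_{C^2}$ bounded. We usually omit the index $i$. Constants are independent of $i$, and all statements are for large $i$.

By \eqref{kappa}, case (c) is contained in (b) if $n\le10$, so in case (c) we assume $n\ge11$. Let $q=1$ in case (a), and $q=4$ otherwise. Fix exponents $\theta$ and $\alpha$ with
\begin{equation}\label{exponents}
0<\theta<\min\{2q,n-2\},\qquad \max\Big\{\frac\theta2,\frac{2\theta}n\Big\}<\alpha<\min\{\theta,q\}.
\end{equation}
Every such $\theta$ admits such an $\alpha$. We take $\theta>\kappa$ in cases (a) and (b), and $\theta=7$ in case (c).

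Use the coordinates above with $P=x_i$, and define $v$, $\ve\to0$ and $V$ by
\[
f(x_i)g_u=v^{\frac4{n-2}}g_P,\qquad \ve=v(x_i)^{-\frac2{n-2}},\qquad V(y)=\ve^{\frac{n-2}2}(Jv)(\ve y).
\]
Then $V(0)=1$ and $\nabla V(0)=0$. In this section $r=|y|\le r_0/\ve$ and $\br r=(1+r^2)^{1/2}$. The functions $f$, $J$, $g_{jl}$, including the coefficients of $\Delta_h$, are evaluated at $\ve y$, and $b_\ve(y)=\ve^2b(\ve y)$.

Let $\bA[w]$ be the Schouten endomorphism of $(w/J)^{4/(n-2)}g_{jl}dy^jdy^l$. Equation \eqref{ceq} becomes
\begin{equation}\label{Veq}
F(\bA[V])=\frac f{f(x_i)}+s\,\omega V^{1-p},\qquad s=c_if_0(x_i)\ve^2\ge0,
\end{equation}
where $\omega=(J/\Lambda)^{p-1}f_0/f_0(x_i)$ is positive and tends to $1$ in $C^\infty_{loc}$. Lemma \ref{chen} and elliptic regularity bound $\log V$ in $C^{3,1/2}_{loc}$. By Theorem \ref{liouville},
\[
\psi:=V-U\to0\quad\text{in }C^3_{loc}(\R^n).
\]

Put $\varphi=J^{1-p}f/f(x_i)$. The scalar curvature equation and Lemma \ref{algebra} give
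\begin{equation}\label{super}
(-\Delta_h+b_\ve)V=n(n-2)J^{1-p}(F+D)(\bA[V])\,V^p\ge n(n-2)\varphi V^p.
\end{equation}
Subtracting $-\Delta_hU=n(n-2)U^p$, we obtain
\begin{equation}\label{psieq}
-\Delta_h\psi-n(n+2)U^{p-1}\psi=\mathcal N+\beta_1U+\beta_2\psi,
\end{equation}
where
\begin{gather*}
\frac{\mathcal N}{n(n-2)}=J^{1-p}\big(s\omega V+D(\bA[V])V^p\big)+\varphi\big(V^p-U^p-pU^{p-1}\psi\big),\\
\beta_1=-b_\ve+n(n-2)(\varphi-1)U^{p-1},\qquad \beta_2=-b_\ve+n(n+2)(\varphi-1)U^{p-1}.
\end{gather*}
Note that $\mathcal N\ge0$ everywhere, however large $V$ may be.

We have $\varphi-1=O((\ve r)^q)$ and $\bar\varphi-1=O((\ve r)^{2q})$. Hence
\begin{equation}\label{beta}
|\beta_1|+|\beta_2|\le C(\ve\br r)^q\br r^{-2}.
\end{equation}
By Lemma \ref{means}(ii) and Young's inequality,
\begin{equation}\label{betabar}
\begin{split}
\bar\beta_1&=b_2\ve^4r^2+b_3\ve^6r^4+O\big(\|H_2\|\ve^6r^4+(\ve\br r)^{2q}\br r^{-2}\big)\\
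&\ge-C(\ve\br r)^{2q}\br r^{-2}.
\end{split}
\end{equation}
Since $\ve\br r\le1$, the powers of $\ve\br r$ in these bounds may be lowered.

\subsection{The estimate from below}

Formula \eqref{Achange}, applied to $\log(1+r^2)$, shows that the Schouten tensor of $(1+r^2)^{-2}g_{jl}$ is that of $g_{jl}$ plus $2(1+r^2)^{-2}g_{jl}+\frac r{1+r^2}\partial_rg_{jl}$. Therefore
\begin{equation}\label{AU}
\bA[U]=2\,\mathrm{Id}+(1+r^2)^2(\ve^2E_2+\ve^3E_3)+O(\ve^4)\quad\text{in }C^\infty_{loc}.
\end{equation}
The $E_m$ are trace-free, so $F(\bA[U])=1+O(\ve^4)$.

The normalization argument in the next proof is due to Chen and Lin \cite{CL}. We apply it with a one-sided bound only.

\begin{proposition}\label{below}
There is $\delta_0>0$ such that
\[
\psi\ge-C(\ve^\alpha+s)\br r^{\alpha+2-n}\quad\text{for }r\le\delta_0/\ve .
\]
Moreover, $\|\psi\|_{C^2(B_\ell)}\le C_\ell(\ve^\alpha+s)$ for each fixed $\ell$.
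\end{proposition}

\begin{proof}
Let $Q=n(n+2)U^{p-1}+\beta_2$. By \eqref{beta} we can fix $\ell_0$ large and $\delta_0$ small so that $|Q|\le\frac12\alpha(n-2-\alpha)r^{-2}$ for $\ell_0\le r\le\delta_0/\ve$. On this annulus
\[
(-\Delta_h-Q)r^{\alpha+2-n}\ge C^{-1}r^{\alpha-n},\qquad(-\Delta_h-Q)\psi\ge\beta_1U\ge-C\ve^\alpha r^{\alpha-n}.
\]
The first inequality shows that the maximum principle holds there. On the outer boundary $\psi\ge-U\ge-C\ve^\alpha r^{\alpha+2-n}$. With $K=\max_{B_{\ell_0}}|\psi|$, we get
\begin{equation}\label{pre}
\psi\ge-C(K+\ve^\alpha)\br r^{\alpha+2-n}\quad\text{for }r\le\delta_0/\ve.
\end{equation}

By \eqref{Veq} and \eqref{AU}, $F(\bA[V])-F(\bA[U])=O(\ve^q+s)$ in $C^1_{loc}$. The left side can be written as a linear operator applied to $\psi$. Its coefficients converge in $C^1_{loc}$ to those of $\frac{U^{-p}}{n(n-2)}(-\Delta-n(n+2)U^{p-1})$. Since $\psi(0)=0$, \eqref{pre} and the Harnack and Schauder estimates give
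\begin{equation}\label{harnack}
\|\psi\|_{C^{2,1/2}(B_\ell)}\le C_\ell(K+\ve^\alpha+s).
\end{equation}

It remains to prove $K\le C(\ve^\alpha+s)$. If this fails, a subsequence of $\psi/K$ converges in $C^2_{loc}$ to a function $\Psi\not\equiv0$ with
\begin{gather*}
\Delta\Psi+n(n+2)U^{p-1}\Psi=0,\\
\Psi(0)=0,\qquad\nabla\Psi(0)=0,\qquad\Psi\ge-C\br r^{\alpha+2-n}.
\end{gather*}
The mean $\bar\Psi$ is a regular radial solution vanishing at the origin, so $\bar\Psi\equiv0$. Hence $\ol{|\Psi|}=2\ol{\Psi^-}\le C\br r^{\alpha+2-n}$. Interior estimates on the balls $B(y,|y|/2)$ then give $\Psi\to0$ at infinity. Every solution that tends to zero is a linear combination of $\partial_1U,\dots,\partial_nU$ and
\[
Z=(r^2-1)(1+r^2)^{-n/2}
\]
(see \cite{CL}). The conditions at the origin force $\Psi\equiv0$, a contradiction.
\end{proof}

\subsection{The estimate from above}

\begin{proposition}\label{above}
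We have
\[
\Theta:=s+\ve^4\|H_2\|^2+\ve^6\|H_3\|^2\le C\ve^\theta,
\]
and there is $\delta\in(0,\delta_0]$ such that $\bar\psi\le C\ve^\theta$ for $r\le\delta/\ve$.
\end{proposition}

\begin{proof}
Average \eqref{psieq}, multiply by $Zr^{n-1}$ and integrate:
\begin{equation}\label{wronskian}
r^{n-1}(Z\bar\psi'-Z'\bar\psi)=-\int_0^r\big(\bar{\mathcal N}+\bar\beta_1U+\ol{\beta_2\psi}\big)Z\,t^{n-1}dt.
\end{equation}

\emph{Step 1: bounded radii.} Since $2\alpha>\theta$, we have $(\ve^\alpha+s)^2=o(\Theta+\ve^\theta)$. By Proposition \ref{below} and \eqref{AU}, on compact sets the trace-free part of $\bA[V]$ is
\[
(1+r^2)^2(\ve^2E_2+\ve^3E_3)+O(\ve^\alpha+s),
\]
and the main term is $O(\Theta^{1/2})$. The product $\langle E_2,E_3\rangle$ is odd. The error terms in \eqref{betabar} are $O(\Theta^{1/2}\ve^4+\ve^{2q})=o(\Theta+\ve^\theta)$. So Lemma \ref{algebra}(i) gives, uniformly on bounded intervals,
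\begin{equation}\label{core}
\bar{\mathcal N}+\bar\beta_1U=\Phi U^p+o(\Theta+\ve^\theta),
\end{equation}
where
\begin{align*}
\Phi={}&(1+r^2)^2\big(n(n-2)s+b_2\ve^4r^2+b_3\ve^6r^4\big)\\
&+n(n-2)c_F(1+r^2)^4\big(\ve^4\ol{|E_2|^2}+\ve^6\ol{|E_3|^2}\big).
\end{align*}
By Lemmas \ref{cubic} and \ref{means}, $\Phi$ is a combination of finitely many fixed outward functions $\Phi_j$. The coefficients are non-negative, and their sum is comparable to $\Theta$. The measure
\[
d\pi=U^pZr^{n-1}dr=\frac{r^2-1}{r^2+1}\Big(r+\frac1r\Big)^{-n}\frac{dr}r
\]
is odd under $r\mapsto1/r$. Thus
\[
\int_0^\ell\Phi_j\,d\pi=\int_1^\ell\big(\Phi_j(r)-\Phi_j(1/r)\big)d\pi+\int_0^{1/\ell}\Phi_j\,d\pi,
\]
which is positive for large $\ell$. We can therefore fix $\ell\ge2$ and $c_0>0$ with
\begin{equation}\label{good}
\int_0^\ell\Phi\,d\pi\ge2c_0\Theta.
\end{equation}
On $[0,\ell]$ the mean of the right side of \eqref{psieq} is $O(\Theta+\ve^\theta)$. Since $\bar\psi(0)=0$, the averaged equation gives
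\begin{equation}\label{inner}
|\bar\psi|\le C(\Theta+\ve^\theta)\quad\text{on }[0,\ell].
\end{equation}

\emph{Step 2: large radii.} Let $\delta\le\delta_0$ and $K=\max_{[0,\delta/\ve]}\bar\psi\ge0$. The constants below do not depend on $\delta$. For $t\ge\ell$ we have $Z>0$ and $\bar{\mathcal N}\ge0$. By \eqref{betabar} and $\theta<n-2$,
\[
\int_\ell^r(\bar{\mathcal N}+\bar\beta_1U)Z\,t^{n-1}dt\ge-C\ve^\theta\int_\ell^\infty t^{\theta+1-n}dt\ge-C\ve^\theta.
\]
Proposition \ref{below} gives
\[
\ol{|\psi|}=\bar\psi+2\ol{\psi^-}\le K+C(\ve^\alpha+s)\br r^{\alpha+2-n}.
\]
Apply \eqref{beta} with the power $q$ to the first term, and with the power $\theta-\alpha\in(0,q)$ to the second. This yields
\[
\int_0^{\delta/\ve}|\ol{\beta_2\psi}|\,|Z|\,t^{n-1}dt\le C\delta^qK+C(\ve^\alpha+s)\ve^{\theta-\alpha}.
\]
Together with \eqref{wronskian}--\eqref{good}, these estimates give
\[
r^{n-1}Z^2(\bar\psi/Z)'\le-c_0\Theta+C\ve^\theta+C\delta^qK\quad\text{for }\ell\le r\le\delta/\ve.
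\]
Integrating from $\ell$ and using \eqref{inner},
\begin{equation}\label{outer}
\bar\psi(r)\le C(\Theta+\ve^\theta)r^{2-n}+\big(-c_0\Theta+C\ve^\theta+C\delta^qK\big)Z_1(r).
\end{equation}
Here $Z_1=Z\int_\ell^rt^{1-n}Z^{-2}dt$ is non-negative and bounded, and tends to $1/(n-2)$.

For small $\delta$, \eqref{inner} and \eqref{outer} imply $K\le C(\Theta+\ve^\theta)$. Decrease $\delta$ so that the term $C\delta^qK$ in \eqref{outer} is at most $\frac{c_0}2(\Theta+\ve^\theta)$, and fix it. Since $V>0$, at $r=\delta/\ve$ we have $\bar\psi\ge-(\ve/\delta)^{n-2}$. Now \eqref{outer} at this radius gives $\Theta\le C\ve^\theta$, and hence $K\le C\ve^\theta$.
\end{proof}

\begin{corollary}
Theorem \ref{apriori} holds in case (c) with $n\ge11$.
\end{corollary}

\begin{proof}
Here $\theta=7$, so $H_2\to0$ and $H_3\to0$. The curvature tensor of $g_{x_0}$ and its gradient therefore vanish at $x_0$. By conformal covariance, $W_g$ and $\nabla W_g$ vanish there, contrary to (c).
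\end{proof}

From now on we are in case (a) or (b), so $\theta>\kappa$.

\section{The re-scaled sequence}\label{rescaled}

We next divide $v$ by the Green's function with pole $x_i$. We return to the notation $r=|x|$.

\begin{lemma}\label{flat}
For $\ve\le r\le r_0$ we have $|\bar\xi|+|\fm|\le Cr^\theta$.
\end{lemma}

\begin{proof}
At these radii $\|H_m\|^2r^{2m}\le Cr^\theta$ for $m=2,3$. This is clear if $2m\ge\theta$, and otherwise it follows from Proposition \ref{above}. So $h=O_*(r^{\theta/2})$ there.

At all radii, $\xi=O_*(r^\alpha)$ by Lemma \ref{green}. Since $\theta<\alpha+4$, Lemma \ref{means}(ii) gives
\[
|\bar b+\ol{b\xi}|\le C\big(\|H_2\|^2r^2+\|H_3\|^2r^4+r^{\theta-2}\big).
\]
By \eqref{xiode}, $|(r^{2-n}\bar\xi)'|\le Cr^{\theta+1-n}$ for $r\ge\ve$. Integrating inward from $r_0$ gives $|\bar\xi|\le Cr^\theta$. The same bound for $r\bar\xi'$ and $r^2\bar\xi''$ follows from \eqref{xiode} and its derivative. Now apply \eqref{mformula} with $d=\theta/2$.
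\end{proof}

Set
\[
\rho=\rho_i=\ve^{1-\theta/n},\qquad\tau=\frac{2\theta}{n-\theta}.
\]
Since $\mu-1=2\kappa/(n-\kappa)$ and $\max\{0,\kappa\}<\theta<n-2$, we have
\begin{equation}\label{tau}
\max\{0,\mu-1\}<\tau<\theta.
\end{equation}
This is the only use of the hypothesis on $\kappa$.

\begin{proposition}\label{close}
There are constants $a_i>0$ such that $\phi=a_iv/G-1$ satisfies
\[
\phi\ge0\ \text{ on }M\setminus\{r<\rho\},\qquad\bar\phi\le C\rho^\tau\ \text{ for }\rho\le r\le3\rho.
\]
\end{proposition}

\begin{proof}
Work in the variable $y$. Let $Y=\rho/\ve$, so that $Y^{-n}=\ve^\theta$ and $Y^{-2}=\rho^\tau$. Put
\[
\mathcal G=|y|^{2-n}(1+\xi(\ve y)),\qquad\Xi=V-\mathcal G+(|y|^{2-n}-U)=\psi-|y|^{2-n}\xi(\ve y).
\]
Consider the annulus $1\le|y|\le\delta'/\ve$, for a small fixed $\delta'\le\delta$. There $0\le|y|^{2-n}-U\le C|y|^{-n}$. Proposition \ref{above} gives $s\le C\ve^\alpha$. Let $\alpha'=\min\{\alpha,2\}$. By \eqref{super} and Proposition \ref{below},
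\begin{align*}
(-\Delta_h+b_\ve)\Xi&\ge n(n-2)\big((\varphi-1)U^p+p\varphi U^{p-1}\psi\big)+b_\ve(|y|^{2-n}-U)\\
&\ge-C(\ve|y|)^\alpha|y|^{-n-2}\ge-C\ve^{\alpha'}|y|^{-n}.
\end{align*}
Also $\Xi\ge-C\ve^\alpha$ on the inner boundary, and $\Xi\ge-C\ve^{n-2}$ on the outer one.

Since $\alpha'>2\theta/n$, we can choose $\gamma\in(0,n-2)$ with $\alpha'+\gamma\theta/n\ge\theta$. If $\delta'$ is small, then $(-\Delta_h+b_\ve)|y|^{-\gamma}\ge C^{-1}|y|^{-\gamma-2}$, and $|y|^{\theta+2-n}$ is also a supersolution. By the maximum principle,
\[
\Xi\ge-C\big(\ve^{\alpha'}|y|^{-\gamma}+\ve^\theta|y|^{\theta+2-n}\big).
\]
On $|y|=Y$ this gives $\Xi\ge-CY^{-n}$, and hence $V\ge(1-C_1Y^{-2})\mathcal G$.

The quotient $V/\mathcal G$ is a constant multiple of $v/G$. Choose $a_i$ so that $1+\phi=(1-C_1Y^{-2})^{-1}V/\mathcal G$. Then $\phi\ge0$ on $\{r=\rho\}$. Since $g_u$ has positive scalar curvature and $\hat g$ is scalar-flat, $\phi$ is $\hat g$-superharmonic. So $\phi\ge0$ on all of $M\setminus\{r<\rho\}$.

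For $Y\le|y|\le3Y$, Proposition \ref{above} and Lemma \ref{flat} give
\[
\bar V\le|y|^{2-n}+CY^{-n},\qquad\bar{\mathcal G}\ge|y|^{2-n}-CY^{-n}.
\]
Hence $\ol{\mathcal G\phi}=(1-C_1Y^{-2})^{-1}\bar V-\bar{\mathcal G}\le CY^{-n}$. As $\phi\ge0$ and $\mathcal G\ge\frac12|y|^{2-n}$ there, $\bar\phi\le CY^{-2}$.
\end{proof}

\section{Analysis of the singularity}\label{singular}

For a pole $P$ and a function $\zeta$, let
\[
B[\zeta]=(1-\zeta)\hat A-\nabla^2_{\hat g}\zeta.
\]
A measurable function $\zeta$ on an annulus or punctured ball about $P$ will be called \emph{weakly admissible} if $0\le\zeta\le1$ and
\begin{equation}\label{weak}
\nu B[\zeta]+(1-\nu)(\tr_{\hat g}B[\zeta])\,\hat g\ge0
\end{equation}
in the sense of distributions. This condition is affine in $\zeta$.

Put $\zeta_i=1-(1+\phi)^{-2/(n-2)}$. The metric $(1-\zeta_i)^{-2}\hat g$ is a constant multiple of $g_{u_i}$, so by \eqref{Achange}
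\[
B[\zeta_i]=(1-\zeta_i)A_{u_i}+\frac{|\nabla\zeta_i|_{\hat g}^2}{2(1-\zeta_i)}\,\hat g.
\]
By Lemma \ref{algebra}(ii) and Proposition \ref{close}, $\zeta_i$ is weakly admissible on $\{\rho_i<r<r_0\}$, and
\begin{equation}\label{zetasmall}
\bar\zeta_i\le C\rho_i^\tau\quad\text{for }\rho_i\le r\le3\rho_i.
\end{equation}

We now regard $\bar\zeta$ and $\fm$ as functions of $t=-\log r$.

\begin{lemma}\label{test}
There is $C$, independent of $P$, with the following property. If $\zeta$ is weakly admissible, and $\eta(t)\ge0$ is smooth with compact support in the domain of $\zeta$, then
\[
\int\bar\zeta\,\Big(\eta''-(\mu-1)\eta'-Ce^{-t/2}(\eta+|\eta'|+|\eta''|)\Big)dt\le\nu\int\fm\,\eta\,dt.
\]
\end{lemma}

\begin{proof}
Evaluate \eqref{weak} on the vector $r\partial_r$. Since $\hat A$ is trace-free, we get $\mathcal P\zeta\le\nu r^2\hat A(\partial_r,\partial_r)$, where
\[
\mathcal P\zeta=\nu r^2(\nabla^2_{\hat g}\zeta+\zeta\hat A)(\partial_r,\partial_r)+(1-\nu)r^2\tr_{g_P}\nabla^2_{\hat g}\zeta.
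\]
Let $\varrho=1/r=e^t$. For the flat metric $r^{-4}|dx|^2=d\varrho^2+\varrho^2g_{S^{n-1}}$, the corresponding operator is
\[
\mathcal P_0=\varrho^2\partial_\varrho^2+\mu\varrho\,\partial_\varrho+(1-\nu)\Delta_{S^{n-1}}=\partial_t^2+(\mu-1)\partial_t+(1-\nu)\Delta_{S^{n-1}}.
\]
Both $h$ and $\xi$ are $O_*(r^{1/2})$, uniformly in $P$. So on the cylinder $\R\times S^{n-1}$ the coefficients of $\mathcal P-\mathcal P_0$ and their derivatives are $O(e^{-t/2})$. Test the inequality against $\eta$ in the product measure, move all derivatives off $\zeta$, and use $\zeta\ge0$.
\end{proof}

\begin{proposition}\label{limit}
There is a weakly admissible function $\zeta$ on a punctured ball about $x_0$ such that
\begin{equation}\label{decay}
\int^\infty\bar\zeta\,e^{\tau t}dt<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Let $T_i=-\log\rho_i$, and fix $t_1$ large. In Lemma \ref{test}, take $\eta$ to be $e^{\tau t}$ times a cut-off which equals $1$ on $[t_1+1,T_i-1]$ and is supported in $(t_1,T_i)$. By \eqref{tau}, $\tau(\tau-\mu+1)>0$. So where the cut-off equals $1$, the factor multiplying $\bar\zeta_i$ is at least $e^{\tau t}/C$.

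The interval $[t_1,t_1+1]$ contributes a bounded amount because $\zeta_i\le1$. So does $[T_i-1,T_i]$, by \eqref{zetasmall}. The right side is bounded by Lemma \ref{flat}, since $\tau<\theta$ and $\rho_i\ge\ve$. Thus
\[
\int_{t_1+1}^{T_i-1}\bar\zeta_i\,e^{\tau t}dt\le C.
\]
In the coordinates $x$, the metrics $\hat g$ with pole $x_i$ converge smoothly, away from the origin, to the one with pole $x_0$. Both this bound and \eqref{weak} therefore pass to a weak-$*$ limit in $L^\infty$ of a subsequence of $\zeta_i$.
\end{proof}

\section{Rigidity and completion of proof}\label{final}

We use the positive mass theorem in the following form. It is due to Schoen and Yau for $n\le7$ \cite{SY79,Sch} and to Witten for spin manifolds \cite{Wit}. For the general case see \cite{SY22} and \cite{BW}, and also \cite{BHHSZ} for $n\le19$.

\begin{theorem}\label{PMT}
A complete scalar-flat $n$-manifold which is asymptotically flat of order greater than $(n-2)/2$ has positive ADM mass, unless it is isometric to $\R^n$.
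\end{theorem}

\begin{theorem}\label{rigid}
Suppose that on a punctured ball about some $P\in M$ there is a weakly admissible $\zeta$ satisfying \eqref{decay}, with $\tau>\max\{0,\mu-1\}$. Then $(M,g)$ is conformal to the round sphere.
\end{theorem}

We assume these hypotheses in the next three subsections.

\subsection{Improved decay}

Write $\fm^\pm\ge0$ for the positive and negative parts of $\fm$.

\begin{lemma}\label{improve}
If $a\ge\tau$ and $\int^\infty\fm^+e^{at}dt<\infty$, then $\int^\infty(\bar\zeta+\fm^-)e^{at}dt<\infty$.
\end{lemma}

\begin{proof}
Let $c=\frac12\tau(\tau-\mu+1)>0$. Choose a smooth function $\gamma:\R\to[\tau,a]$ with $|\gamma'|\le c$, equal to $a$ on $(-\infty,0]$ and to $\tau$ near $+\infty$. For large $T$ put $\eta_T(t)=\exp\int_0^t\gamma(t'-T)\,dt'$. Then $\eta_T\le e^{at}$ for $t\ge0$, with equality for $t\le T$. Moreover,
\[
\eta_T''-(\mu-1)\eta_T'=\big(\gamma'+\gamma(\gamma-\mu+1)\big)\eta_T\ge c\,\eta_T,\qquad|\eta_T'|+|\eta_T''|\le C\eta_T.
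\]
Apply Lemma \ref{test} to $\eta_T$, cut off on $[t_1,t_1+1]$ and on $[S,S+1]$. Here $t_1$ is large but independent of $T$. The second cut-off contributes at most $C_T\int_S^{S+1}\bar\zeta e^{\tau t}dt$, which tends to $0$ as $S\to\infty$. We are left with
\[
\int_{t_1+1}^T\Big(\frac c2\,\bar\zeta+\nu\fm^-\Big)e^{at}dt\le C+\nu\int_{t_1}^\infty\fm^+e^{at}dt,
\]
where $C$ is independent of $T$.
\end{proof}

\subsection{Tangent cone analysis}

\begin{proposition}\label{vanish}
At $P$ we have $H_m=0$ for all $m\le(n-2)/2$.
\end{proposition}

\begin{proof}
Otherwise let $m$ be the least degree with $H_m\ne0$. Then $2\le m\le(n-2)/2$, and so $n\ge m+4$. Both $h$ and $\xi$ are $O_*(r^m)$, the latter by Lemma \ref{green}. By Lemma \ref{means}(i), $\bar b+\ol{b\xi}=O(r^{2m-2})$. Since $m+1<2m\le n-2$, formulas \eqref{xiode} and \eqref{mformula} give $\fm=O(r^{m+1})$. Hence $\int^\infty\bar\zeta e^{mt}dt<\infty$, by Lemma \ref{improve} if $m\ge\tau$ and by \eqref{decay} otherwise. It follows that
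\begin{equation}\label{zetazero}
\rho^{-m}\zeta(\rho x)\to0\quad\text{in }L^1_{loc}(\R^n\setminus\{0\})\text{ as }\rho\to0.
\end{equation}

Let $\hat g_\rho$ be the pull-back of $\rho^2\hat g$ by $x\mapsto\rho x$, and let $g_\infty=r^{-4}|dx|^2$. Along a sequence $\rho\to0$ we have, in $C^\infty_{loc}(\R^n\setminus\{0\})$,
\[
\rho^{-m}(\hat g_\rho-g_\infty)\to\dot g=r^{-4}H_m+\chi_0\,g_\infty
\]
for some function $\chi_0$. Let $S$ be the linearized Schouten tensor at the flat metric $g_\infty$ in the direction $\dot g$. It is trace-free because $\hat A$ is. By \eqref{zetazero}, the pull-backs of $\rho^{-m}B[\zeta]$ converge to $S$ as distributions. Then \eqref{weak} gives $\nu S\ge0$, and therefore $S=0$.

The linearized curvature tensor $\mathcal R$ in the direction $\dot g$ thus equals its Weyl part. By conformal covariance this is $r^{-4}W'(H_m)$, where a prime again denotes linearization at $|dx|^2$. In the Euclidean coordinates $z=x/r^2$ of $g_\infty$, the components of $\mathcal R$ are homogeneous of degree $-m-2\in[2-n,0)$. By the Bianchi identities, $\mathcal R$ is divergence-free and its components are harmonic. A homogeneous harmonic function with degree in this range is a constant multiple of $|z|^{2-n}$. If $|z|^{2-n}$ times a constant tensor is divergence-free, the tensor is zero. We conclude that $W'(H_m)=0$.

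As $n\ge4$, the contracted Bianchi identity now shows that $A'(H_m)$ is a Codazzi tensor. So $A'(H_m)=\partial^2w$ for a homogeneous polynomial $w$ of degree $m$. Lemma \ref{means}(i) gives $Ric'(H_m)(x,x)=0$, that is,
\[
(n-2)m(m-1)w+r^2\Delta w=0.
\]
The eigenvalues of $r^2\Delta$ on homogeneous polynomials are non-negative, so $w=0$. Hence the full linearized curvature tensor of $H_m$ vanishes. Since $H_mx=0$, contracting it with $x$ in the second and fourth slots gives $m(m+1)H_m=0$, a contradiction.
\end{proof}

\subsection{The mass}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $d=\frac n2-\frac34$, so that $\frac{n-2}2<d<n-2$. By Proposition \ref{vanish} and Lemma \ref{green}, $h$ and $\xi$ are $O_*(r^d)$. By Lemma \ref{means}(i) and \eqref{xiode}, there is a constant $c_P$ with
\[
\bar\xi=c_Pr^{n-2}+O(r^{2d}),
\]
and this expansion may be differentiated twice. Formula \eqref{mformula} gives
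\begin{equation}\label{mmass}
\fm=-2(n-1)c_Pr^{n-2}+O(r^{2d}).
\end{equation}

In the coordinates $z=x/r^2$,
\[
\hat g_{jl}=\Big(1+\frac4{n-2}\,\xi\Big)\delta_{jl}+h_{jl}+O_*(|z|^{-2d}).
\]
So $\hat g$ is asymptotically flat of order $d$. Consider the ADM integrand $(\partial_j\hat g_{jl}-\partial_l\hat g_{jj})z^l/|z|$. The contribution of $h$ is $O(|z|^{-N-1})$, because $hz=0$ and $\tr h=O_*(|z|^{-N})$. The spherical mean of the integrand is therefore $4(n-1)c_P|z|^{1-n}+O(|z|^{-2d-1})$. Thus the mass is a positive multiple of $c_P$.

If $c_P>0$, then \eqref{mmass} contradicts Lemma \ref{improve} with $a=\max\{\tau,n-2\}$. By Theorem \ref{PMT}, $(M\setminus\{P\},\hat g)$ is Euclidean space. Then $M$ is simply connected and locally conformally flat, so it is conformal to the round sphere by Kuiper's theorem.
\end{proof}

\subsection{Completion of proof}

In cases (a) and (b), Proposition \ref{limit}, \eqref{tau} and Theorem \ref{rigid} show that $(M,g)$ is conformal to the round sphere, which was excluded. Case (c) was settled, or reduced to (b), in Section \ref{blowup}. This proves Theorem \ref{apriori}, and with it Theorems \ref{Main2} and \ref{Main}.

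\section{Appendix}

\subsection{Proof of Lemma \ref{cubic}}

Since $Ric(P)=0$, the tensor $H_2$ is a multiple of $W_P(\cdot,x,\cdot,x)$. It is divergence-free and $A'(H_2)=0$. Thus (i) follows from $\|\partial H_2\|^2\ge\|\partial_rH_2\|^2=4\|H_2\|^2$, and (ii) from
\[
(1+r^2)^4\ol{|E_2|^2}=4r^4(1+r^2)^2\|H_2\|^2.
\]

Now let $H=H_3$. We have $Hx=0$ and $\tr H=0$, and $\dv\dv H=0$ because $R=O(r^2)$. The quadratic vector field $X=-\frac1{n+1}\dv H$ satisfies $x\cdot X=0$ and $\dv X=0$. Then $x\cdot\Delta X=0$, so the constant vector $\Delta X$ vanishes. Define
\[
T_{jl}=\partial_jX_l+\partial_lX_j,\qquad Q_{jl}=x_jX_l+x_lX_j,\qquad H^1=r^2T-Q.
\]
Direct computation gives
\[
Tx=X,\quad H^1x=0,\quad\dv H^1=-(n+1)X,\quad\Delta H^1=2(n+1)T.
\]
So $H^0=H-H^1$ is divergence-free and $H^0x=0$, whence $(\Delta H^0)x=0$. A symmetric tensor that is linear in $x$ and annihilates $x$ is zero. The components of $H^0$ are therefore harmonic cubics.

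It follows that on the unit sphere $H^0$ is $L^2$-orthogonal to $T=H^1+Q$. Also, $Q$ is pointwise orthogonal to $H^0$ and $H^1$. So $H^0$, $H^1$, $Q$ are mutually orthogonal in $L^2$. The field $H^1X$ is tangent to the spheres, which gives
\[
\|H^1\|^2=\langle H^1,T\rangle=-2\langle\dv H^1,X\rangle=2(n+1)\|X\|^2=(n+1)\|Q\|^2.
\]
In particular $\|\dv H\|^2=\frac{n+1}2\|H^1\|^2\le\frac{n+1}2\|H\|^2$. The components of $H$ are odd cubics, so the Poincar\'e inequality on $S^{n-1}$ gives $\|\partial H\|^2\ge(9+n-1)\|H\|^2$. This proves (i).

For (ii), the formulas above give $A'(H)=-\frac{3(n+1)}{2(n-2)}T$. With $H^0$, $H^1$, $Q$ evaluated at $x/r$,
\[
(1+r^2)E_3=3r^3H^0-\frac{3r}{2(n-2)}\Big(\big(n+1-(n-5)r^2\big)H^1+(n+1)(1+r^2)Q\Big).
\]
Therefore
\[
(1+r^2)^4\ol{|E_3|^2}=9r^6(1+r^2)^2\|H^0\|^2+\frac9{4(n-2)^2}\Phi_*(r)\|H^1\|^2,
\]
where
\begin{align*}
\Phi_*&=r^2(1+r^2)^2\Big(\big(n+1-(n-5)r^2\big)^2+(n+1)(1+r^2)^2\Big)\\
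&=(r+1/r)^2(c_2r^4+c_3r^6+c_4r^8),
\end{align*}
with $c_2=(n+1)(n+2)$, $c_3=-2(n+1)(n-6)$ and $c_4=n^2-9n+26>0$.

It remains to show that $\Phi_*$ is outward. We have
\[
2c_2+3c_3+4c_4=144,\qquad4c_4-2c_2=2(n-10)(n-11)-120\ge-120.
\]
For $r>1$, the numbers $S_j=\sinh(2j\log r)/j$ are positive, increasing and convex in $j$. Hence
\begin{align*}
\frac{\Phi_*(r)-\Phi_*(1/r)}{2(r+1/r)^2}&=144S_3+4c_4(S_4-S_3)-2c_2(S_3-S_2)\\
&\ge144S_3-120(S_3-S_2)>0.
\end{align*}
This proves the lemma. \qed

\subsection{On the range $k\le n/2-1$}

We prove the second assertion of Theorem \ref{Sharp} by capping off the periodic radial solutions of \cite{V,CHY}. Related non-compactness results on the sphere appear in \cite{LNW}.

The Schouten endomorphism of $w(t)^{-2}(dt^2+g_{S^{n-1}})$ has the eigenvalue $\lambda=\frac12(w^2-w'^2)$ with multiplicity $n-1$, and the eigenvalue $ww''-\frac12(w^2+w'^2)$. It follows that
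\begin{equation}\label{radial}
\binom nk(\lambda^kw^{-n})'=\sigma_k\cdot(w^{-n})',
\end{equation}
and that the metric is $k$-admissible if $\lambda>0$ and $\sigma_k>0$.

For small $\epsilon$, let $w_\epsilon$ solve
\[
w''=w-\frac{n\epsilon}{2k}w^{n-1}(1+\epsilon w^n)^{\frac1k-1},\qquad w'(0)=0,
\]
where $w(0)$ is the root of $w^{2k}=1+\epsilon w^n$ near $1$. Then $(2\lambda)^k=1+\epsilon w_\epsilon^n$, so $\sigma_k=2^{-k}\binom nk$ by \eqref{radial}. Also $w_\epsilon=\cosh t+O(\epsilon)$ in $C^\infty_{loc}$.

Let $\epsilon>0$. The function $s=\log w_\epsilon$ satisfies
\[
s'^2=1-\Pi(s)^{1/k},\qquad\Pi(s)=e^{-2ks}+\epsilon e^{(n-2k)s}.
\]
The equation $\Pi=1$ has two simple roots $0<s_-<s_+$, with $s_-\to0$ and $s_+\to\infty$ as $\epsilon\to0$. So $s$ increases from $s_-$ to $s_+$ in a time $T\ge s_+-s_-$, and it is even about $t=T$. Since $\Pi''\ge\Pi$, comparison with a hyperbolic cosine gives $\Pi\le e^{-d/2}$ on $[s_-,s_+]$ for small $\epsilon$, where $d$ is the distance to the nearer endpoint. Hence
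\[
T=\int_{s_-}^{s_+}(1-\Pi^{1/k})^{-1/2}ds\le s_++C.
\]
As $n-2k\ge2$, we obtain $\epsilon e^{2T}\le C\epsilon e^{(n-2k)s_+}\le C$.

Define $w=\cosh t$ for $t\le-1$ and $w=w_\epsilon$ on $[0,T]$. Interpolate on $[-1,0]$ with a fixed cut-off, and extend evenly about $T$. Write the round metric as $g=\cosh^{-2}(t-T)(dt^2+g_{S^{n-1}})$. Then $u=\log(w/\cosh(t-T))$ is smooth and $k$-admissible on $S^n$, and it descends to $\mathbf{RP}^n$.

This function solves \eqref{hessk} for some $f_\epsilon$, which equals a fixed positive constant outside $\{-1\le t\le0\}$ and its mirror image. On that set $f_\epsilon$ differs from the constant by $O(\epsilon)$ in $C^2$ as a function of $t$, while $|\nabla t|_g^2+|\nabla^2t|_g\le Ce^{2T}$. So $\|\log f_\epsilon\|_{C^2}$ is bounded. But at the poles $u=-T\to-\infty$. \qed

\end{document}
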